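\documentclass[reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\hO}{\widehat{\mathcal{O}}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\tB}{\widetilde{\mathfrak{B}}}
\newcommand{\vs}{v_{\mathrm{ss}}}
\newcommand{\vn}{v_{\mathrm{nil}}}
\newcommand{\ad}{\operatorname{ad}}

\begin{document}
\title{Convergence of normal forms along Bruno's set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an assertion of Bruno from 1975: under his arithmetic condition, Bruno's formal invariant set of any singular holomorphic vector field is analytic, and the normalization converges on it. We also extend the Siegel--Bruno linearization theorem to germs of complex spaces with arbitrary singularities.
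\end{abstract}
\maketitle

\section{Introduction}

Let $v$ be a germ of holomorphic vector field vanishing at $0\in\C^n$. Let $\lambda=(\lambda_1,\dots,\lambda_n)\neq0$ be the eigenvalues of its linear part, and put $L=\operatorname{diag}(\lambda)$. The Poincar\'e--Dulac theorem gives formal \emph{normalizing coordinates} $y$, in which $v$ becomes $\dot y=\Psi(y)$, where the field $\Psi(y)-Ly$ has nilpotent linear part and commutes with $Ly$. The formal fields $\vs=\sum\lambda_jy_j\partial/\partial y_j$ and $\vn=v-\vs$ do not depend on the choice of $y$.

Normalizing coordinates usually diverge. Let $\Omega(m)$ be the maximum of $1$ and of the numbers $|\langle\alpha,\lambda\rangle-\lambda_j|^{-1}$, where $\alpha\in\mathbb{N}^n$, $|\alpha|\le m$ and $\langle\alpha,\lambda\rangle\ne\lambda_j$. Bruno's condition is
\[
\sum_{k\ge1}2^{-k}\log\Omega(2^k)<\infty. \tag{$\omega$}
\]
Under this condition he proved the following convergence theorem.

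\begin{thm}[\cite{Br71}]\label{Bruno}
If $(\omega)$ holds and $\Psi(y)=a(y)Ly$ for a formal series $a$, then $v$ has holomorphic normalizing coordinates.
\end{thm}

For a general field, Bruno \cite{Br75,Br89} introduced the formal set $\mathcal{B}$ of points $y$ at which, for some value of a parameter $a$,
\begin{equation}\label{set}
\Psi(y)=aLy,\qquad \big(D\Psi(y)-aL\big)^n=0.
\end{equation}
At $y=0$ the second equation forces $a=1$. So we put $a=1+b$ and let $\tB\subset\C[[x,b]]$ be the ideal of the equations \eqref{set}, expressed in the original coordinates $x$. The ideal of $\mathcal{B}$ is $\fB=\tB\cap\C[[x]]$. We call a formal ideal \emph{convergent} if it is generated by convergent series.

Bruno asserted that $\mathcal{B}$ is analytic when the eigenvalues are purely imaginary and satisfy $(\omega)$. Mart\'in-Vega and Panazzolo \cite{M-P} recently pointed out that the works containing this assertion do not prove it, and that they could not locate a complete proof. They took up the case of logarithmic fields, which are those tangent to all coordinate hyperplanes. This leaves the following problem.

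\medskip
\noindent\textbf{Question.} Is $\fB$ convergent for every vector field satisfying $(\omega)$?
\medskip

Our main result says that it is. There is no restriction on the resonances, on the Jordan blocks, or on the position of the eigenvalues in $\C$.

\begin{thm}\label{main1}
Assume $(\omega)$. Then $\fB$ is convergent, so that $\mathcal{B}$ is a germ of analytic set. There are holomorphic coordinates $z$ and normalizing coordinates $y$ with $z_j-y_j\in\fB$ for all $j$. The germ $\mathcal{B}$ is invariant under $v$, and each solution in $\mathcal{B}$ near $0$ has the form $z(t)=e^{aLt}z(0)$, with a constant $a$ close to $1$.
\end{thm}

Under the hypothesis of Theorem \ref{Bruno}, the substitution $a=a(y)$ solves \eqref{set} identically. Then $\fB=0$, and we recover that theorem.

We deduce Theorem \ref{main1} from a statement about the locus $a=1$, which holds on all its infinitesimal neighborhoods.

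\begin{thm}\label{main2}
Assume $(\omega)$, and let $\fb$ be the ideal generated by the components of $\vn$ and the entries of $(D\vn)^n$. Then $\fb$ is convergent. For every $p\ge1$ there are holomorphic coordinates $z$ such that
$$\vs(z_j)\equiv\lambda_jz_j \pmod{\fb^p},\qquad j=1,\dots,n.$$
\end{thm}

The method also shows that formal linearizability implies holomorphic linearizability on any germ of complex space, reduced or not.

\begin{thm}\label{main3}
Assume $(\omega)$, and let $I\subset\C\{x\}$ be an ideal with $v(I)\subset I$. If the components of $\vn$ lie in $I\C[[x]]$, then there are holomorphic coordinates $z$ such that $v(z_j)\equiv\lambda_jz_j\pmod I$ for all $j$.
\end{thm}

\begin{rem}
Our iteration is Bruno's order-doubling scheme \cite{Br71,Ma}, combined with Grauert's division \cite{Gr}. Normalization along a subvariety goes back to P\"oschel \cite{Po}, for submanifolds invariant under a map, and to Stolovitch \cite{St}, for monomial ideals. Eliasson, Fayad and Krikorian \cite{EFK} found analytic sets filled by invariant tori near a Diophantine torus of a Hamiltonian system. The closest work is \cite{M-P}, whose main statement concerns the locus where $\vs$ and $\vn$ are collinear. We do not use that statement.
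\end{rem}

\begin{rem}
The second equation in \eqref{set} cannot be omitted, even for logarithmic fields. On $\C^4$ with coordinates $(x_1,x_2,q,t)$, take
$$v=x_1\partial_{x_1}-\sqrt2\,x_2\partial_{x_2}+q\big((1+g)q-t\big)\partial_q,\qquad g=\sum_{\alpha\ne0}x_1^{\alpha_1}x_2^{\alpha_2}.$$
This field satisfies $(\omega)$. Put $\mu_\alpha=\alpha_1-\sqrt2\,\alpha_2$ and $h=\sum_{\alpha\ne0}x_1^{\alpha_1}x_2^{\alpha_2}/(t-\mu_\alpha)$. Since $th-v(h)=g$, the series $\hat q=q/(1-qh)$ satisfies $v(\hat q)=\hat q(\hat q-t)$. So the first equation in \eqref{set} alone gives the ideal generated by $q(\hat q-t)$. If this ideal were convergent, so would be the solution $q=t/(1+th)$ of $\hat q=t$. But $h$ diverges, because $\inf|\mu_\alpha|=0$.
\end{rem}

\section{Proof of main results}

We begin with notation. Put $\cO=\C\{x\}$ and $\hO=\C[[x]]$, and let $\m$ be the maximal ideal of $\hO$. All vector fields vanish at $0$. For a field $u$ and an ideal $J$, we write $u\in J$ if all components of $u$ lie in $J$. This does not depend on the coordinates. We use Krull's intersection theorem and the faithful flatness of $\hO$ over $\cO$ freely.

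The splitting $v=\vs+\vn$ is characterized by inducing the Jordan decomposition of $v$ on every $\hO/\m^k$ (see \cite{Ma}). It therefore induces the Jordan decomposition on $\hO/J$ for every $v$-stable ideal $J$ containing a power of $\m$.

We use coordinates in which the semisimple part of the linear part of $v$ is $S=\sum\lambda_jx_j\partial_j$. The \emph{weight} of $x^\alpha$ is $\langle\alpha,\lambda\rangle$, and that of $x^\alpha\partial_j$ is $\langle\alpha,\lambda\rangle-\lambda_j$. Terms of a field that have weight $0$ are \emph{resonant}. The operator $A=\ad S$ multiplies each term by its weight. Let $\Pi$ delete the resonant terms, and put $P=A^{-1}\Pi$. Modulo each $\m^k$, weight projections and $P$ are polynomials in $S$ or $A$. Hence they preserve membership in any $S$-stable ideal. We write
$$v=S+N+E,\qquad E=\Pi v,$$
so that $N$ is resonant and has nilpotent linear part.

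\begin{defn}
For a formal field $u$ on $\C^n$ with nilpotent linear part, let $\fb(u)\subset\m$ be the ideal generated by the components of $u$ and the entries of $(Du)^n$.
\end{defn}

Modulo the components of $u$, a change of coordinates conjugates $Du$. So $\fb(u)$ is independent of the coordinates, and $\fb=\fb(\vn)$. If $u$ is resonant, each generator has a single weight, so $\fb(u)$ is $S$-stable.

For $f=\sum f_\alpha x^\alpha$, put $\|f\|_\rho=\sum|f_\alpha|\rho^{|\alpha|}$. The norm of a field or of a matrix is the sum of the norms of its entries. We need the following form of Grauert's division theorem.

\begin{lem}[\cite{Gr}]\label{division}
Suppose that $\|g_i-x^{\gamma_i}\|_\rho\le\frac12\rho^{|\gamma_i|}$ for $i=1,\dots,s$. There is a linear operator $R$ on the series of finite norm such that
$$f-Rf\in(g_1,\dots,g_s),\qquad \|Rf\|_\rho\le2\|f\|_\rho,$$
and no monomial of $Rf$ is divisible by any $x^{\gamma_i}$. If each $g_i$ has a single weight, then $R$ commutes with the weight projections.
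\end{lem}

\begin{proof}
Assign each monomial of $f$ to the first $x^{\gamma_i}$ dividing it, if there is one. This gives $f=\sum q_ix^{\gamma_i}+r$ with $\sum\|q_i\|_\rho\rho^{|\gamma_i|}+\|r\|_\rho=\|f\|_\rho$. Then $f=\sum q_ig_i+r+f'$, where $f'=\sum q_i(x^{\gamma_i}-g_i)$ has norm at most $\frac12\|f\|_\rho$. Repeat with $f'$ and sum the resulting series.
\end{proof}

Order monomials by degree and then lexicographically. The \emph{leading} monomial of a series is its smallest one. Let $\Gamma(J)$ be the ideal generated by the leading monomials of the elements of $J$. It is unchanged by coordinate changes that are diagonal or tangent to the identity. Looking at the leading monomial, we see that
\begin{equation}\label{order}
\text{if $f\in J+\m^m$ has no monomial in $\Gamma(J)$, then $f\in\m^m$.}
\end{equation}

Suppose that $g_1,\dots,g_s$ have leading monomials $x^{\gamma_i}$ with $|\gamma_i|\le d$. Replace $x_j$ by $\epsilon^{(d+1)^{n-j}}x_j$ with $\epsilon$ small, and divide each $g_i$ by its leading coefficient. This does not change $S$, and it achieves
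\begin{equation}\label{scale}
\sum_{|\alpha|=|\gamma_i|,\ \alpha\ne\gamma_i}|(g_i)_\alpha|\le\frac14,\qquad i=1,\dots,s.
\end{equation}

The next lemma compares the formal ideal $\fb$ with the convergent ideal $\fb(N)$.

\begin{lem}\label{compare}
Let $M\ge2$ and $p\ge3$.
\begin{enumerate}
\item If $u,u'$ have nilpotent linear parts and $u'-u\in\fb(u)^3+\m^M$, then $\fb(u')+\m^{M-1}=\fb(u)+\m^{M-1}$.
\item If $E\in\fb(N)^p+\m^M$, then
$$\vn-N\in\fb(N)^p+\m^M,\qquad \fb+\m^{M-1}=\fb(N)+\m^{M-1}.$$
\end{enumerate}
\end{lem}

\begin{proof}
(1) The entries of $u'-u$ and $Du'-Du$ lie in $\fb(u)^2+\m^{M-1}$. So the generators of $\fb(u)$ and $\fb(u')$ agree modulo this ideal, and Nakayama's lemma applies.

(2) The ideal $J'=\fb(N)^p+\m^M$ is stable under $S$ and $N$, and $E(\hO)\subset J'$. On $\hO/J'$ we therefore have $v=S+N$, where $S$ is semisimple, $N$ is nilpotent and $[S,N]=0$. Hence $\vn-N\in J'$. The last assertion follows from (1).
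\end{proof}

The nilpotency of the Jacobian matrix enters through the following lemma. It lets us solve the homological equation by a finite sum.

\begin{lem}\label{nilpotent}
Let $N$ be resonant with nilpotent linear part, and put $\mathfrak{c}=\fb(N)$. Let $p\ge2$ and $\nu=np^2$. Let $E'\in\mathfrak{c}^p$ be a field, and put $T=\ad(N+E')$. Then $T$ preserves membership in $\mathfrak{c}^p$, and $(PT)^\nu u\in\mathfrak{c}^p$ for every field $u$.
\end{lem}

\begin{proof}
Put $f_j=N(x_j)$. Since $N(\hO)\subset(f_1,\dots,f_n)\subset\mathfrak{c}$, the field $N$ induces an $\hO/\mathfrak{c}$-linear derivation $\delta$ of $\bigoplus_i\mathfrak{c}^i/\mathfrak{c}^{i+1}$. It maps $\mathfrak{c}/\mathfrak{c}^2$ into the span of the classes $[f_j]$, and
$$\delta[f_j]=\sum_l(\partial_lf_j)[f_l].$$
The entries of $(DN)^n$ lie in $\mathfrak{c}$, so $\delta^n[f_j]=0$. Thus $\delta^{n+1}=0$ on $\mathfrak{c}/\mathfrak{c}^2$. By the Leibniz rule, $\delta^{in+1}=0$ on $\mathfrak{c}^i/\mathfrak{c}^{i+1}$.

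On $(\mathfrak{c}^i/\mathfrak{c}^{i+1})^n$, the operator $\ad N$ is the difference of the commuting operators $\delta$ and $DN$. So $(\ad N)^{(i+1)n}$ vanishes there.

For $u\in\mathfrak{c}^i$ we have
$$[E',u]=Du\cdot E'-DE'\cdot u\in\mathfrak{c}^p+\mathfrak{c}^{p-1+i}.$$
So $\ad E'$ preserves membership in $\mathfrak{c}^p$ and acts as zero on $(\mathfrak{c}^i/\mathfrak{c}^{i+1})^n$ for $i<p$. Finally, $P$ preserves membership in each $\mathfrak{c}^i$ and commutes with $\ad N$. Hence $(PT)^{(i+1)n}$ sends fields in $\mathfrak{c}^i$ to fields in $\mathfrak{c}^{i+1}$ for $i<p$. The sum of these exponents is at most $\nu$.
\end{proof}

We turn to the theorems. We first derive Theorem \ref{main1} from Theorem \ref{main2}.

\medskip
\noindent\textbf{Proof of Theorem \ref{main1}.}
Put $\cO'=\C\{x,b\}$ and $\hO'=\C[[x,b]]$. Extend $v$, $\vs$ and $\vn$ to $\C^{n+1}$ by letting them kill $b$. Put $a=1+b$ and $B=D_x(v-a\vs)$. The ideal generated by the components of $v-a\vs$ and the entries of $B^n$ does not depend on the coordinates $x$, so it equals $\tB$. In normalizing coordinates each of its generators has a single weight. Hence $\tB$ is stable under $\vs$, and therefore under $v$.

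Consider the holomorphic field
$$v/a=\vs+u,\qquad u=(\vn-b\vs)/a.$$
The field $u$ commutes with $\vs$ and has nilpotent linear part, so this is the Jordan decomposition of $v/a$. The eigenvalues $(\lambda,0)$ satisfy $(\omega)$, because $\langle\alpha,\lambda\rangle=\langle\alpha+e_1,\lambda\rangle-\lambda_1$. Modulo the components of $u$,
$$Du\equiv\frac1a\begin{pmatrix}B&*\\0&0\end{pmatrix}.$$
The entries of $(Du)^{n+1}$ therefore lie in $\tB$, so $\fb(u)\subset\tB$.

Apply Theorem \ref{main2} to $v/a$ with $p=2$. The ideal $\fb(u)$ is convergent. Moreover, there are holomorphic coordinates $\zeta$ on $\C^{n+1}$ and a field $S'$, linear and diagonal in $\zeta$, with $\vs-S'\in\fb(u)^2$. Replacing $\vs(x_j)$ by $S'(x_j)$ changes the generators of $\tB$ by elements of $\fb(u)$ and makes them convergent. Thus $\tB=\tB_0\hO'$ for an ideal $\tB_0\subset\cO'$.

At $x=0$ the eigenvalues of $B$ are $-b\lambda_j$, so $B^n$ does not vanish identically on the $b$-axis. By the Weierstrass theorem, $\mathcal{M}=\cO'/\tB_0$ is a finite $\cO$-module, and $\mathcal{M}\otimes_{\cO}\hO=\hO'/\tB$. Let $\fB_0$ be the kernel of $\cO\to\mathcal{M}$. Flatness gives $\fB=\fB_0\hO$, so $\fB$ is convergent.

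Let $y_j\in\hO$ be the component of $x_j$ in the $\lambda_j$-eigenspace of $\vs$, computed modulo every power of $\m$. Then $y_j-x_j\in\m^2$, and the $y_j$ are normalizing coordinates. Modulo $\tB$, the field $\vs$ acts as $S'$. So $y_j$ is congruent to the part of weight $\lambda_j$ of the Taylor series of $x_j$ in $\zeta$, and this subseries converges. The class of $y_j$ in $\hO'/\tB$ thus lies both in $\mathcal{M}$ and in the image of $\hO$. The cokernel of $\cO\to\mathcal{M}$ embeds in its completion, so there is $z_j\in\cO$ with $z_j-y_j\in\fB$. After subtracting an element of $\fB_0$, we may also assume that $z_j-y_j\in\m^2$. Then $z$ is a coordinate system.

Finally, $v(a)=0$ and
$$v(z_j)\equiv a\vs(z_j)\equiv a\lambda_jz_j\pmod{\tB}.$$
So the flow on the invariant germ defined by $\tB_0$ is $\dot z=aLz$, $\dot a=0$. This germ projects onto $\mathcal{B}$ by a finite map, which gives the last assertion.
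\hfill$\Box$

\medskip
\noindent\textbf{Proof of Theorem \ref{main2}.}
We may assume $p\ge4$. Put $J=\fb^p$. Let $x^{\gamma_1},\dots,x^{\gamma_s}$ generate $\Gamma(J)$, and put $d=\max|\gamma_i|$. If $J=0$, take $s=d=0$. Put $m_k=2^k+3$, so that $m_{k+1}=2m_k-3$, and fix $k_0$ with $m_{k_0}\ge4d+8$.

\smallskip
\emph{Step 1. Preparation.}
After a polynomial change of coordinates tangent to the identity, we have $E\in\m^{m_{k_0}+1}$. By Lemma \ref{compare}(2), the ideals $\fb(N)^p$ and $J$ agree modulo $\m^{m_{k_0}}$. So $\fb(N)^p$ contains series $g_i$ with leading monomials $x^{\gamma_i}$. Projecting onto a weight, we may assume that each $g_i$ has a single weight. Rescale so that \eqref{scale} holds, and call the resulting field $v_{k_0}=S+N_{k_0}+E_{k_0}$.

For a resonant field $N$, let $G_l(N)$ denote the products of $p$ of the defining generators of $\fb(N)$. Each has a single weight that does not depend on $N$. Write $g_i=\sum_la_{il}G_l(N_{k_0})$ with each $a_{il}$ of the appropriate weight. Truncate the $a_{il}$ to polynomials of degree at most $d$, and define
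$$g_i(N)=\sum_la_{il}G_l(N)\in\fb(N)^p.$$
Each $g_i(N)$ has a single weight, and it is a fixed polynomial in $x$, $N$ and $DN$. The series $g_i(N_{k_0})$ has leading term $x^{\gamma_i}$ and satisfies \eqref{scale}.

For $k\ge k_0$ we construct decreasing radii $\rho_k\le1$ and fields $v_k=S+N_k+E_k$ such that
\begin{gather}
E_k\in\fb(N_k)^p+\m^{m_k+1},\label{Ha}\\
v_k-v_{k_0}\in\m^{d+2},\qquad \|D(v_k-v_{k_0})\|_{\rho_k}\le(1-2^{-k})\rho_k^{d+1}.\label{Hb}
\end{gather}
Each $v_k$ is obtained from $v_{k_0}$ by a holomorphic change of coordinates tangent to the identity. The ideal $J$ is always read in the current coordinates, so $\Gamma(J)$ does not change.

By \eqref{Hb}, the norms of $v_k$, $Dv_k$, $v_k-S$ and $D(v_k-S)$ at radius $\rho_k$ are at most a constant $K\ge1$. This constant is independent of $k$ and of the small initial radius $\rho_{k_0}$. Passing to resonant parts does not increase norms. So \eqref{scale} and \eqref{Hb} give
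$$\|g_i(N_k)-x^{\gamma_i}\|_{\rho_k}\le\big(\tfrac14+K'\rho_k\big)\rho_k^{|\gamma_i|},$$
with $K'$ also independent of $k$ and $\rho_{k_0}$. We fix $\rho_{k_0}$ so small that $K'\rho_{k_0}\le\frac14$. Then Lemma \ref{division} applies to the $g_i(N_k)$ at radius $\rho_k$. Both \eqref{Ha} and \eqref{Hb} hold for $k=k_0$.

\smallskip
\emph{Step 2. Doubling the order.}
Assume \eqref{Ha} and \eqref{Hb}. Drop the index $k$, and put $\mathfrak{c}=\fb(N)$. Divide the components of $E$ by the $g_i(N)$, and put
$$r=RE,\qquad E'=E-r\in\mathfrak{c}^p.$$
The field $r$ has no resonant terms, and $\|r\|_\rho\le2K$. By \eqref{Ha} and Lemma \ref{compare}(2), we have $r\in\mathfrak{c}^p+\m^m=J+\m^m$. Hence $r\in\m^m$ by \eqref{order}.

Put $v'=S+N+E'$, so that $v=v'+r$. With $T$ and $\nu$ as in Lemma \ref{nilpotent}, define
$$\hat\chi=\sum_{i=0}^{\nu}(-PT)^iPr\in\m^m.$$
This field has no resonant terms. Since $\ad v'=A+T$, the sum telescopes, and Lemma \ref{nilpotent} gives
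\begin{equation}\label{hom1}
\Pi[v',\hat\chi]-r=\Pi T(-PT)^\nu Pr\in\mathfrak{c}^p.
\end{equation}
The field $[S+N,\hat\chi]$ has no resonant terms, so
\begin{equation}\label{hom2}
(1-\Pi)[v',\hat\chi]=(1-\Pi)[E',\hat\chi]\in\mathfrak{c}^{p-1}.
\end{equation}

Let $\chi$ be the part of $\hat\chi$ of degree less than $2m$. Put $\Phi_k=\Phi=\mathrm{id}+\chi$, and define
$$v_{k+1}=\Phi^*v=(1+D\chi)^{-1}(v\circ\Phi).$$
Since $\chi$ and $r$ lie in $\m^m$, Taylor's formula gives
$$v_{k+1}\equiv v-[v,\chi]\equiv v'+r-[v',\hat\chi]\pmod{\m^{2m-1}}.$$
By \eqref{hom1} and \eqref{hom2},
$$E_{k+1}\in\mathfrak{c}^p+\m^{2m-1},\qquad N_{k+1}-N\in\mathfrak{c}^{p-1}+\m^{2m-1}.$$
As $p-1\ge3$, Lemma \ref{compare}(1) shows that $\fb(N_{k+1})$ and $\mathfrak{c}$ agree modulo $\m^{2m-2}$. Since $2m-2=m_{k+1}+1$, this proves \eqref{Ha} for $k+1$. Note also that $v_{k+1}-v\in\m^m\subset\m^{d+2}$.

\smallskip
\emph{Step 3. Estimates.}
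Put $Q=m\,\Omega(2m)/\rho$, so that $Q\ge m\ge8$. The field $\chi$ can be computed by discarding terms of degree at least $2m$ after each operation. On polynomial fields of degree less than $2m$ we have
$$\|Pu\|_\rho\le\Omega(2m)\|u\|_\rho,\qquad \|Du\|_\rho\le\frac{2m}{\rho}\|u\|_\rho.$$
Also $\|N+E'\|_\rho\le3K$. Hence there is $C_1$, independent of $k$, with
\begin{equation}\label{chi}
\|\chi\|_\rho,\ \|D\chi\|_\rho\le Q^{C_1}.
\end{equation}

For a constant $C_2\ge1$ to be chosen, put
$$\theta=Q^{-C_2/m},\qquad \sigma=\theta\rho,\qquad \rho_{k+1}=\theta^2\rho,\qquad \varepsilon=\theta^{m-1}Q^{C_1}.$$
Then $1-\theta\ge1/(2m)$. Since $\chi\in\m^m$, both $\|\chi\|_\sigma$ and $\|D\chi\|_\sigma$ are at most $\varepsilon$. If $C_2$ is large in terms of $C_1$, then $\varepsilon\le\rho/(2m)$. In particular, $\sigma+\varepsilon\le\rho$ and $\varepsilon\le\frac12$. Comparing majorants, we obtain for every series $f$
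\begin{equation}\label{comp}
\|f\circ\Phi\|_\sigma\le\|f\|_\rho,\qquad \|f\circ\Phi-f\|_\sigma\le\varepsilon\|Df\|_\rho.
\end{equation}

The identity
$$v_{k+1}-v=(1+D\chi)^{-1}\big(v\circ\Phi-v-D\chi\cdot v\big)$$
now gives $\|v_{k+1}-v\|_\sigma\le4K\varepsilon$. Since $l\theta^{l-1}\le(1-\theta)^{-1}$ for all $l\ge1$, it follows that
$$\|D(v_{k+1}-v)\|_{\rho_{k+1}}\le\frac{4K\varepsilon}{(1-\theta)\sigma}\le8K\theta^{m-2}Q^{C_1+1}.$$
On the other hand, $2^k\le Q$ and $1/\rho\le Q$, so
$$2^{-k-1}\rho_{k+1}^{d+1}\ge\tfrac12\,\theta^{2d+2}Q^{-d-2}.$$
As $m\ge4d+8$, we have $\theta^{m-2d-4}\le Q^{-C_2/2}$. We can therefore fix $C_2$, independently of $k$, so that
\begin{equation}\label{incr}
\|D(v_{k+1}-v_k)\|_{\rho_{k+1}}\le2^{-k-1}\rho_{k+1}^{d+1}.
\end{equation}
For $f\in\m^{d+1}$, the quantity $\rho^{-d-1}\|f\|_\rho$ is nondecreasing in $\rho$. Thus \eqref{Hb} for $k$ and \eqref{incr} give \eqref{Hb} for $k+1$. This completes the induction.

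\smallskip
\emph{Step 4. The limit.}
The numbers $\ell_k=\log(1/\rho_k)$ satisfy
$$\ell_{k+1}=\Big(1+\frac{2C_2}{m_k}\Big)\ell_k+\frac{2C_2}{m_k}\log\big(m_k\Omega(2m_k)\big).$$
We have $2^k\le m_k\le2^{k+1}$, so $(\omega)$ shows that $\ell_k$ is bounded. Hence $\rho_k$ decreases to some $\rho_\infty>0$.

The compositions $\Phi_{k_0}\circ\dots\circ\Phi_k$ converge $\m$-adically. By \eqref{comp}, their components have norm at most $\rho_{k_0}$ at radius $\rho_\infty$. Their limit is therefore a holomorphic change of coordinates.

In these coordinates write $v=S+N+E$. We have $v-v_k\in\m^{m_k}$, so \eqref{Ha} gives $E\in\fb(N)^p+\m^{m_k-1}$ for all $k$. Hence $E\in\fb(N)^p$. Lemma \ref{compare}(2) now applies for every $M$, and it yields
$$\fb=\fb(N),\qquad \vn-N\in\fb^p.$$
The field $N$ is a subseries of the holomorphic field $v-S$, so $\fb$ is convergent. Finally, $\vs-S=E+N-\vn\in\fb^p$.
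\hfill$\Box$

\medskip
\noindent\textbf{Proof of Theorem \ref{main3}.}
We may assume that $I$ is a proper ideal. Put $J=I\hO$, and define $\gamma_i$, $d$, $m_k$ and $k_0$ from $\Gamma(J)$ as above. In polynomial coordinates that approximate normalizing ones closely enough, $\vs-S\in\m^{m_{k_0}}$. Choose $g_i\in I$ with leading monomials $x^{\gamma_i}$, and rescale so that \eqref{scale} holds.

We run the same iteration, with two changes. The divisors at step $k$ are the $g_i$ written in the current coordinates. Condition \eqref{Ha} is replaced by
\begin{equation}\label{Hc}
w:=v_k-S\in J+\m^{m_k}.
\end{equation}
This holds for $k=k_0$ because $\vn\in J$.

Drop the index $k$, and put $r=Rw$. Then $w-r\in J$, and $r\in\m^m$ by \eqref{order}. Consequently
\begin{equation}\label{w}
w(f)\in J+\m^{2m-1}\qquad\text{for all }f\in\m^m.
\end{equation}
The space $W=(J+\m^{2m-1})\cap\m^m$ is stable under $v$. By \eqref{w}, it is stable under $S=v-w$. Since $W$ contains $\m^{2m-1}$, it is also stable under the weight projections.

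Let $y_j$ be the component of $x_j$ in the $\lambda_j$-eigenspace of $\vs$. On $\hO/(J+\m^m)$ we have $v=S$, so $y_j\equiv x_j+\psi_j\pmod J$ for some $\psi_j\in\m^m$. Since $\vn\in J$, we have $v(y_j)\equiv\lambda_jy_j\pmod J$. With \eqref{w}, this gives
$$r(x_j)+(S-\lambda_j)\psi_j\in W.$$
Projecting onto the weight $\lambda_j$, we find that the components of $(1-\Pi)r$ lie in $W$.

Let $\chi$ be the part of $Pr$ of degree less than $2m$, and put $\Phi_k=\mathrm{id}+\chi$. The new coordinates $x'=\Phi_k^{-1}(x)$ satisfy $x_j'\equiv x_j-\chi(x_j)\pmod{\m^{2m-1}}$. Using \eqref{w} again, we obtain
$$v(x_j')-\lambda_jx_j'\equiv r(x_j)-(S-\lambda_j)\chi(x_j)\equiv\big((1-\Pi)r\big)(x_j)\equiv0$$
modulo $J+\m^{2m-1}$. This proves \eqref{Hc} for $k+1$.

The field $\chi$ lies in $\m^m$ and satisfies \eqref{chi}, so Step 3 applies unchanged. Take $K$ large enough to bound $\|Dg_i\|_\rho$ as well. Then \eqref{comp} gives $\|g_i\circ\Phi_k-g_i\|_\sigma\le K\varepsilon$, and the estimate \eqref{incr} holds also for $g_i\circ\Phi_k-g_i\in\m^m$. So the transformed $g_i$ satisfy the analogue of \eqref{Hb}. By \eqref{scale}, Lemma \ref{division} applies to them at every step, provided that $\rho_{k_0}$ is small.

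Step 4 now gives holomorphic coordinates in which $v-S\in J$. The components of $v-S$ converge, so they lie in $J\cap\cO=I$.
\hfill$\Box$

\end{document}
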